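# The index in the Margulis lemma for Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovitch and Wilking proved that on an $n$-dimensional manifold with $Rc\geq-(n-1)$, the loops in a small ball generate a group with a nilpotent subgroup of index at most $C(n)$. Their proof gives no value for $C(n)$. We show that $C(n)\leq\exp(Cn\log^2n)$ for an absolute constant $C$. Since $C(n)\geq 12^{\lfloor n/3\rfloor}$, the optimal index is $\exp(n^{1+o(1)})$. The main tools are a dimension-free variance estimate for displacement functions and an entropy inequality for towers of covering maps.

## Introduction

By Jordan's theorem, a finite subgroup of $GL_n(\mathbb C)$ has an abelian subgroup of index bounded in terms of $n$. The true size of this bound was found much later: using the classification of finite simple groups, Collins [Co] showed that it is $(n+1)!$ for large $n$. The counterpart of Jordan's theorem under a lower curvature bound is the generalized Margulis lemma.

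In 1992, Fukaya and Yamaguchi [FY] proved that under a lower sectional curvature bound, short loops generate a virtually nilpotent group. In 2010, Kapovitch, Petrunin and Tuschmann [KPT] bounded the index in terms of the dimension. In 2011, Kapovitch and Wilking settled the case of Ricci curvature, which Gromov had conjectured.

**Theorem 0.1** ([KW, Theorem 1]). *There are constants $\epsilon(n),C(n)>0$ with the following property. If $M^n$ is complete and $Rc>-(n-1)$ on $B_1(p)$, then the image of $\pi_1(B_{\epsilon(n)}(p),p)\to\pi_1(B_1(p),p)$ has a nilpotent subgroup of index at most $C(n)$.*

This theorem was extended to $RCD$ spaces in [DSZZ]. Both proofs argue by contradiction. The theory of approximate groups [BGT], recently made quantitative [Gu], gives a finite-by-nilpotent subgroup. It does not control the finite kernel, so it does not bound the index.

The qualitative picture for $Rc\geq0$ is now rather complete. The fundamental group need not be finitely generated in any dimension $n\geq4$ [BNS1, WY], and "nilpotent" cannot be replaced by "abelian" [BNS2]. In 2019, Xu [Xu] made a companion result of [KW] quantitative: a finitely generated subgroup of the fundamental group needs at most $n^{n^{20n}}$ generators. For the index itself, we know of no explicit bound in the literature.

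**Question 0.2.** *How fast does the optimal $C(n)$ grow?*

We answer this up to logarithmic factors in the exponent.

**Theorem 0.3.** *There is an absolute constant $C$, and for each $n\geq2$ there is $\epsilon(n)>0$, with the following property. If $M^n$ is complete and $Rc\geq-(n-1)$ on $B_1(p)$, then the image of*
$$\pi_1(B_{\epsilon(n)}(p),p)\longrightarrow\pi_1(B_1(p),p)$$
*has a normal nilpotent subgroup of index at most $\exp(Cn\log^2n)$.*

In particular this applies to $\pi_1(M)$ when $M$ is closed with almost nonnegative Ricci curvature.

**Corollary 0.4.** *Let $M^n$ be complete with $Rc\geq0$. Every finitely generated subgroup of $\pi_1(M)$ has a normal nilpotent subgroup of index at most $\exp(Cn\log^2n)$, and is generated by at most $Cn^2\log^2n$ elements.*

**Remark 0.5.** Nilpotent subgroups of the binary icosahedral group have index at least $12$. Products of Poincaré spheres with a flat torus therefore give $C(n)\geq12^{\lfloor n/3\rfloor}$. So the optimal index satisfies $\log C(n)=n^{1+o(1)}$.

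We do not close the gap between $n$ and $n\log^2n$. We use Theorem 0.1 as a qualitative input, so our $\epsilon(n)$ is not explicit. The nilpotent subgroup in [KW] has a nilpotent basis of length at most $n$, which we do not claim for our larger subgroup. The proof uses the classification of finite simple groups.

There are three ingredients. They concern a finite abelian group $V$ of deck transformations and its displacement functions.

The **first** is that displacement varies little from point to point. Along the interior of a minimizing geodesic of the quotient, all displacement functions are stable simultaneously. Moreover, the logarithm of the least displacement in any given subset of $V$ is concentrated. These estimates are related to the rescaling theorem of [KW] and to the work of Colding and Naber [CN], from which we take the idea of smoothing distance functions by the heat flow. We compare heat kernels instead of following gradient flows, and this makes the local losses polynomial in $n$.

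The **second** is an entropy inequality. In a tower of coverings, the entropy gained by successive layers, in time windows placed in increasing order, has total size about $n\log n$. It rests on the monotonicity of the Fisher metric of the heat kernel, which appears in Chow–Koirala [CK] and Koirala [Ko].

The **third** links the first two. If a group normalizes $V$, then many of its elements nearly preserve displacement. Their commutators with $V$ are short elements, and short elements produce entropy.

Parts I and II develop these ingredients. In Part III, finite group theory reduces Theorem 0.3 to two model actions which they control.

## Part I. Displacement functions

### 1. Conventions

The letters $C,c$ denote positive absolute constants which may change from line to line. To localize the curvature assumption later, we allow a weight. In Sections 1–6, $X$ is a complete connected $n$-manifold with a smooth measure $m=e^{-\varphi}\mathrm{vol}$. We put $N=2n\geq4$ and assume
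$$Rc_N:=Rc+\nabla^2\varphi-\frac{d\varphi\otimes d\varphi}{N-n}\geq-\kappa,\qquad \kappa=N^{-C_0}.$$
The absolute constant $C_0\geq10$ is fixed in the proof of Proposition 5.2. Only the constants in Proposition 4.2 and its consequences depend on it.

All groups in these sections are finite and act freely by measure-preserving isometries. Quotients of $X$ then satisfy the same assumptions. We write $\delta_g(x)=d(x,gx)$. This function is $2$-Lipschitz, and
$$\delta_{gh}\leq\delta_g+\delta_h,\qquad \delta_{ghg^{-1}}(gx)=\delta_h(x).$$

We use volume comparison in two forms. First,
$$m(B_R(x))\leq(R/r)^Ne^Rm(B_r(x))\qquad(r\leq R).\tag{1.1}$$
Second, contract $S\subset B_{10}(z)$ toward $z$ by a factor $\lambda\leq1$ along minimizing geodesics. Then the image has measure at least $c\lambda^Nm(S)$.

Let $\Delta$ be the weighted Laplacian, $P_t=e^{t\Delta}$, and $p_t$ the heat kernel. All times satisfy $0<t\leq1/\kappa$. We need the following standard estimates [BGL, Wa]:
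$$|\nabla P_tf|^2\leq e^{2\kappa t}P_t|\nabla f|^2,\tag{1.2}$$
$$\int|\nabla_y\log p_t(x,y)|^2p_t(x,y)\,dm(y)\leq CN/t,\tag{1.3}$$
$$\mathrm{KL}\big(p_t(x,\cdot)\,\|\,p_t(y,\cdot)\big)\leq d(x,y)^2/t,\tag{1.4}$$
$$P_t(d_Z^2)\leq e^{\kappa t}(d_Z^2+2Nt).\tag{1.5}$$
The first three are the Bakry–Émery estimate, the integrated Li–Yau inequality and the log-Harnack inequality. Here $\mathrm{KL}$ is relative entropy. In (1.5), $d_Z$ is the distance to a closed set, and the estimate follows from $\Delta d_Z^2\leq2N+\kappa d_Z^2$. Gaussian bounds for $p_t$ and its derivatives justify the differentiations and integrations by parts below.

In Sections 2–5, $V$ is an abelian group acting on $X$, written additively, and $\bar X=X/V$. Each $\delta_v$ is $V$-invariant, so it is a function on $\bar X$. We fix $p\in X$ and write $B_r$ for the ball in $\bar X$ about the image of $p$.

### 2. Displacement along geodesics

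For $v\in V$, put $a=p_t(x,\cdot)$, $b=p_t(vx,\cdot)$ and
$$U_v(x,t)=\frac12\int_X\frac{(a-b)^2}{a+b}\in[0,1].$$
This function is $V$-invariant, and $\frac14\|a-b\|_1^2\leq U_v\leq\frac12\|a-b\|_1$. From (1.4) with Pinsker's inequality, and from (1.5),
$$U_v\leq\tfrac14\ \text{ if }t\geq16\delta_v^2,\qquad U_v\geq\tfrac12\ \text{ if }300Nt\leq\delta_v^2.\tag{2.1}$$
By (1.2), the quadratic form
$$\mathcal R_t(f)=e^{2\kappa t}P_t|\nabla f|^2-|\nabla P_tf|^2$$
is nonnegative at every point.

**Lemma 2.1.** *For every $V$-invariant Lipschitz function $f$,*
$$|\nabla U_v|^2\leq-C\partial_tU_v,\qquad\langle\nabla U_v,\nabla P_tf\rangle^2\leq-C\,\partial_tU_v\cdot\mathcal R_t(f).$$

*Proof:* Let $\eta=(a-b)/(a+b)$. The partial derivatives of $\frac12(a-b)^2/(a+b)$ in $a$ and $b$ are $\phi_1=\eta-\eta^2/2$ and $\phi_2=-\eta-\eta^2/2$. Since $a(1-\eta)=b(1+\eta)=2ab/(a+b)$, we have
$$a\nabla\phi_1+b\nabla\phi_2=0,\tag{2.2}$$
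$$\int\big(a|\nabla\phi_1|^2+b|\nabla\phi_2|^2\big)\leq\int(a+b)|\nabla\eta|^2=-\partial_tU_v.\tag{2.3}$$
Regard $\phi_1,\phi_2$ as fixed functions. For $e\in T_xX$,
$$dU_v(e)=d(P_t\phi_1)(e)+d(P_t\phi_2)(v_*e).$$
The first estimate follows from (1.2) and (2.3).

Now take $e=\nabla P_tf(x)$, so that $v_*e=\nabla P_tf(vx)$. Polarizing $\mathcal R_t$ and using (2.2) gives
$$dU_v(e)=-\mathcal R_t(f,\phi_1)(x)-\mathcal R_t(f,\phi_2)(vx).$$
The second estimate follows from the Cauchy–Schwarz inequality for $\mathcal R_t$ and (2.3). $\square$

Call $x,z\in\bar X$ **$K$-comparable** if $K^{-1}\delta_v(x)\leq\delta_v(z)\leq K\delta_v(x)$ for all $v\in V$.

**Lemma 2.2.** *Let $\gamma:[0,\ell]\to\bar X$ be a minimizing unit speed geodesic with $\ell\leq10$. Let $\varrho=\min(s,\ell-s)>0$ and $|s'-s|\leq c\varrho/N$. Then $\gamma(s)$ and $\gamma(s')$ are $C\sqrt N$-comparable.*

*Proof:* Lift $\gamma$ to $X$. Let $f$ and $f^-$ be the distances to the orbits of its initial and final points. Then $f+f^-\geq\ell$, with equality on $\gamma$. By (1.5), for $t\leq32$ we have $P_tf\leq f+CNt/f$ along $\gamma$, and likewise for $f^-$. Hence
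$$|P_tf(\gamma(u))-u|\leq CNt/\varrho\qquad\text{for }u\text{ between }s\text{ and }s'.\tag{2.4}$$
Put $E(u,t)=1+e^{2\kappa t}-2\partial_uP_tf(\gamma(u))$. As $|\nabla f|\leq1$,
$$|\dot\gamma-\nabla P_tf|^2+\mathcal R_t(f)\leq E.$$
Splitting $\dot\gamma=\nabla P_tf+(\dot\gamma-\nabla P_tf)$ in Lemma 2.1 gives
$$|\partial_uU_v|^2\leq-C\partial_tU_v\cdot E.$$
By (2.4), the integral of $E$ between $s$ and $s'$ is at most $CNt/\varrho$.

For $t_0\leq16$, let $\bar U(u)$ be the average of $U_v(\gamma(u),t)$ over $t\in[t_0,2t_0]$. Since $0\leq U_v\leq1$, the Cauchy–Schwarz inequality gives
$$|\bar U(s')-\bar U(s)|\leq C\Big(\frac{|s'-s|}{t_0}\Big)^{1/2}\Big(\frac{Nt_0}{\varrho}\Big)^{1/2}<\frac14.$$
If $\delta_v(\gamma(s))\leq1$, take $t_0=16\delta_v(\gamma(s))^2$. Then $\bar U(s')<\frac12$, and (2.1) gives $\delta_v(\gamma(s'))^2\leq600Nt_0$. If $\delta_v(\gamma(s))>1$, the required upper bound follows from the Lipschitz property. Finally, exchange $s$ and $s'$. $\square$

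In the next lemma the constants depend on a parameter $\varepsilon\in(0,\frac1{10})$. It will be fixed as an absolute constant in Section 3.

**Lemma 2.3.** *There are a number $L$ with $\log L\leq CN\log^2N$ and a set $\Omega\subset B_1$ with $m(B_1\setminus\Omega)\leq\varepsilon m(B_1)$, such that for every $x\in\Omega$:*

1. *all points of $B_1$ outside a set of measure $\varepsilon m(B_1)$ are $L$-comparable with $x$;*
2. *the points of $B_2$ which are $C\sqrt N$-comparable with $x$ have measure at least $N^{-CN}m(B_1)$.*

*Proof:* Fix $z\in B_1$ and $0<\xi<1/N$. Let $Y$ be the set of $x\in B_1$ for which the segment from $z$ to $x$ cannot be prolonged minimally past $x$ by $\xi$ times its length.

Contract $Y$ toward $z$ by the factors $(1+\xi)^{-j}$, for $0\leq j\leq1/(N\xi)$. The images are disjoint up to null sets, because their maximal prolongation factors lie in disjoint intervals. They lie in $B_{1+2/N}$, and each has measure at least $cm(Y)$. By (1.1),
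$$m(Y)\leq CN\xi\,m(B_1).$$

Take $\xi=c\varepsilon^2/N$. Call a pair in $B_1\times B_1$ good if its segment can be so prolonged at each end, one end at a time. Let $\Omega$ consist of those $x$ whose bad partners have measure at most $\varepsilon m(B_1)$. Fubini's theorem gives the bound on $m(B_1\setminus\Omega)$.

For a good pair, apply Lemma 2.2 repeatedly from each endpoint to the midpoint, along the segment prolonged at that endpoint. This takes $CN\log(1/\xi)$ steps and proves (1).

For $x\in\Omega$, contract its good partners toward $x$ by the factor $c\xi/N$. By one application of Lemma 2.2, the resulting points are $C\sqrt N$-comparable with $x$. Volume comparison gives (2). $\square$

### 3. Concentration of the least displacement

Put $T=c_1N^{-10}$, with $c_1$ a small absolute constant. For $x_0\in\bar X$, let $\mu_{x_0}$ be the heat kernel measure of $\bar X$ at time $T$, centered at $x_0$. Choose $x_0$ uniformly in $B_{1-2/N}$, and then choose $x$ with law $\mu_{x_0}$. By (1.1) and (1.5),
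$$\Pr(x\in S)\leq C\frac{m(S)}{m(B_1)},\qquad\Pr(x\notin B_{1-1/N})\leq CN^3T.\tag{3.1}$$
We fix $\varepsilon$, and then $c_1$, so small that $\Pr(x\notin\Omega)\leq0.01$ and the exceptional events in the next proof have probability less than $10^{-3}$.

**Lemma 3.1.** *Suppose $Y\subset V\setminus\{0\}$ contains an element $v$ with $\delta_v(p)\leq1$. Put $\lambda=\min_{v\in Y}\delta_v$. There is a function $r(x_0)\in(0,1]$ such that*
$$\Pr\big(N^{-C}r(x_0)\leq\lambda(x)\leq N^Cr(x_0)\big)\geq0.99.$$

*Proof:* **Step (1).** Let $U=\min_{v\in Y}U_v$. It satisfies the inequalities of Lemma 2.1 almost everywhere. Let $\psi:\bar X\to[0,1]$ be $N$-Lipschitz, equal to $1$ on $B_{1-1/N}$ and to $0$ outside $B_1$.

Fix $t\leq T$. Working in $L^2(\bar X)$, set
$$u=\psi U(\cdot,t),\qquad f=\int_0^{2T}P_su\,ds,$$
$$\mathcal V=\langle u,u-P_{2T}u\rangle,\qquad\mathcal E=\int_{B_1}(-t\partial_tU).$$
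Then $-\Delta f=u-P_{2T}u$. The spectral theorem gives
$$\|\Delta f\|^2\leq\mathcal V,\qquad\|\nabla f\|^2\leq2T\mathcal V,\qquad\mathcal V\leq\int\langle\nabla u,\nabla P_tf\rangle+t\|\nabla u\|^2.$$
It also gives
$$\int\mathcal R_t(f)=e^{2\kappa t}\|\nabla f\|^2-\|\nabla P_tf\|^2\leq Ct\mathcal V.$$
Insert $\nabla u=\psi\nabla U+U\nabla\psi$ and apply Lemma 2.1. We obtain
$$\mathcal V\leq C\sqrt{\mathcal E\mathcal V}+\|\nabla\psi\|\sqrt{2T\mathcal V}+C\mathcal E+2t\|\nabla\psi\|^2.$$
Therefore
$$\mathcal V\leq C\mathcal E+CN^2T\,m(B_1).\tag{3.2}$$

**Step (2).** Given $x_0$, let $x'$ be a second independent point with law $\mu_{x_0}$. Since $\int\big(P_Tu^2-(P_Tu)^2\big)=\mathcal V$,
$$\mathbb E\,(u(x)-u(x'))^2\leq C\mathcal V/m(B_1).$$

Put $\Lambda=\min(\lambda,\sqrt T)$. By Lemma 2.3(1), there is $\Lambda_0$ such that $\Lambda_0/L\leq\Lambda\leq L\Lambda_0$ on $B_1$, outside a set of measure $\varepsilon m(B_1)$. We discard the exceptional events that $x$ or $x'$ lies in this set or outside $B_{1-1/N}$.

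Let $I=[\Lambda_0^2/L^2,\min(T,L^2\Lambda_0^2)]$. Since $\int\mathcal E\,dt/t\leq m(B_1)$, (3.2) gives
$$\mathbb E\int_I(u(x)-u(x'))^2\frac{dt}t\leq C+CN^2T\log L\leq C.$$
Suppose $\Lambda(x')\geq K\sqrt N\Lambda(x)$, with $K$ large. By (2.1), $u(x')-u(x)\geq\frac14$ on a subinterval of $I$ of logarithmic length at least $\log(K^2/4800)$. So this event has probability at most $C/\log K+10^{-3}$.

Choose $K$ to be a large absolute constant, and let $r(x_0)$ be a median of $\Lambda$ under $\mu_{x_0}$. By symmetry between $x$ and $x'$, the ratio $\Lambda(x)/r(x_0)$ lies between $(K\sqrt N)^{-1}$ and $K\sqrt N$ with probability at least $0.993$. On $B_1$ we have $\lambda\leq3$, and so $\Lambda\leq\lambda\leq3\Lambda/\sqrt T$. The conclusion follows. $\square$

## Part II. Entropy and conjugation

### 4. Entropy in a tower of coverings

For $W\leq V$, let $p_t^W$ be the heat kernel of $X/W$. Define
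$$\mathcal H_W(x,t)=-\int p_t^W\log p_t^W\,dm(y),\qquad J_W(x,t)=\int\frac{|\nabla_xp_t^W|^2}{p_t^W}\,dm(y).$$
These are functions of $x\in\bar X$. The heat equation in $x$ gives
$$(\partial_t-\Delta)\mathcal H_W=J_W.\tag{4.1}$$
The heat equation in $y$ and (1.3) give the first estimate below. Applying (1.2) to the fixed function $-\log p_t^W(x,\cdot)$ gives the second:
$$0\leq\partial_t\mathcal H_W\leq CN/t,\qquad|\nabla\mathcal H_W|^2\leq CN/t.\tag{4.2}$$

Put $\theta(t)=(1-e^{-2\kappa t})/\kappa\geq t/2$ and $D_W=\theta J_W$. The next lemma is the Fisher monotonicity of [CK, Ko]. We include the proof.

**Lemma 4.1.** *We have $0\leq D_W\leq n$. Moreover $D_W(x,t)$ is nonincreasing in $t$ and under enlargement of $W$.*

*Proof:* The number $J_W(x,t)$ is the trace of the quadratic form
$$e\longmapsto\sup_f\frac{\big(dP_tf(e)\big)^2}{\mathrm{Var}_t(f)},\qquad\mathrm{Var}_t(f)=\big(P_tf^2-(P_tf)^2\big)(x).$$
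Here $f$ ranges over bounded $W$-invariant functions, which proves monotonicity in $W$. Next,
$$\mathrm{Var}_t(f)=\int_0^t\Psi(s)\theta'(s)\,ds,\qquad\Psi(s)=e^{2\kappa s}P_s|\nabla P_{t-s}f|^2(x).$$
By (1.2), $\Psi$ is nondecreasing. So for $s<t$,
$$|\nabla P_tf|^2(x)\leq\frac{\mathrm{Var}_s(P_{t-s}f)}{\theta(s)}\leq\frac{\mathrm{Var}_t(f)}{\theta(t)}.$$
This gives $D_W\leq n$. Using $P_{t-s}f$ as a test function at time $s$ gives monotonicity in $t$. $\square$

For $W'\leq W$, put $A=W/W'$. The **entropy of the covering** $X/W'\to X/W$ is
$$h=\mathcal H_{W'}-\mathcal H_W.$$
If $y$ has law $p_t^{W'}(x,\cdot)$, then $h(x,t)$ is the conditional entropy of $y$ given its image in $X/W$. Equivalently, it is $\log|A|$ minus the relative entropy of $p_t^{W'}(x,\cdot)$ with respect to its $A$-average. Hence $h$ is nondecreasing in $t$.

**Proposition 4.2.** *Let $0=W_0\leq W_1\leq\dots\leq W_s\leq V$, and put $h_i=\mathcal H_{W_{i-1}}-\mathcal H_{W_i}$. Let $0<t_1\leq\dots\leq t_s\leq1/\kappa$ and $K\geq2$. Then for every $x_0$,*
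$$\sum_{i=1}^s\int\big[h_i(x,t_i)-h_i(x,t_i/K)\big]\,d\mu_{x_0}(x)\leq CN\log(NKs).$$

*Proof:* Let $s_0$ be the number of indices with $t_i\leq T/s^2$. By (4.1), integration by parts, (4.2) and (1.3),
$$\frac d{dt}\int h_i\,d\mu_{x_0}\leq\frac2t\int(D_{W_{i-1}}-D_{W_i})\,d\mu_{x_0}+\frac{CN}{\sqrt{tT}}.$$
Integrate over $[t_i/K,t_i]$ and sum over $i\leq s_0$. The last term contributes at most $CN$. In the other term substitute $t=\sigma t_i$. For each $\sigma\in[1/K,1]$, Lemma 4.1 and the ordering of the times give
$$\sum_{i\leq s_0}\big[D_{W_{i-1}}(x,\sigma t_i)-D_{W_i}(x,\sigma t_i)\big]\leq D_{W_0}(x,\sigma t_1)\leq n.$$
So these indices contribute at most $2n\log K+CN$.

For $i>s_0$, enlarge every time interval to $[T/(Ks^2),1/\kappa]$. The sum of the increments is then the increment of $\mathcal H_{W_{s_0}}-\mathcal H_{W_s}$. By (4.2), this is at most $CN\log(Ks^2/(T\kappa))$. $\square$

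**Lemma 4.3.** *Let $h$ and $A$ be as above, and measure displacement in $X/W'$.*

1. *If every element of a nonempty set $\Sigma\subset A$ moves $x$ by at most $\sqrt t/10$, then $h(x,t)\geq\log|\Sigma|-0.01$.*
2. *Suppose $Z\subset A$ contains every element which moves $x$ by less than $\varrho$, where $\varrho\leq3$. If $t\leq c\varrho^2/N^2$, then $h(x,t)\leq\log|Z|+0.01$.*

*Proof:* (1) Let $\nu$ be the average of the heat kernel measures centered at $\sigma x$, for $\sigma\in\Sigma$. Its image in $X/W$ is the heat kernel measure there. Its conditional entropy over that image is at least $\log|\Sigma|$. Thus its entropy is at least $\mathcal H_W+\log|\Sigma|$.

On the other hand, the entropy of $\nu$ exceeds $\mathcal H_{W'}$ by the average relative entropy of its components with respect to $\nu$. This average can only increase if $\nu$ is replaced by $p_t^{W'}(x,\cdot)$. By (1.4), it is at most $0.01$.

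(2) Write the random point as $y=ay_0$, where $a\in A$ and $y_0$ is a measurably chosen point of its orbit nearest to $x$. Then $h$ is at most the Shannon entropy $H(a)$, and $\delta_a(x)\leq2d(x,y)$.

Let $j\geq0$ be the least integer with $\delta_a(x)<2^j\varrho$. By (1.5),
$$\mathbb E[4^j;\ j\geq1]\leq\beta:=CNt/\varrho^2.$$
In particular $H(j)\leq C\sqrt\beta$. If $j=0$, there are at most $|Z|$ choices for $a$. If $j\geq1$, a $\varrho$-net and (1.1) give at most $|Z|\exp(CN2^j)$ choices. Hence
$$H(a)\leq\log|Z|+CN\beta+C\sqrt\beta,$$
which proves (2). $\square$

### 5. Actions on abelian normal subgroups

We first record a rough bound for the rank. Only its logarithm will matter for the index.

**Proposition 5.1.** *Suppose $V\cong(\mathbb Z/q)^k$, with $q$ prime, is generated by elements moving $p$ by at most $1$. Then $k\leq CN^2\log^2N$.*

*Proof:* Fix $y\in\Omega$ and choose Gromov's short generators at $y$. Thus $v_i$ has least displacement $r_i$ at $y$ among the elements outside $W_{i-1}=\langle v_1,\dots,v_{i-1}\rangle$. We have $r_1\leq\dots\leq r_k\leq3$.

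By (3.1) and Lemma 2.3(1), there is $x_0$ for which at least half of $\mu_{x_0}$ lies on points of $B_1$ that are $L$-comparable with $y$. At such a point $x$, we have $\delta_{v_i}(x)\leq\min(Lr_i,7)$, and every element outside $W_{i-1}$ has displacement at least $r_i/L$.

Take $t_i=100\min(Lr_i,7)^2$ and $K=CN^2L^4$. Lemma 4.3 gives
$$h_i(x,t_i)-h_i(x,t_i/K)\geq\log2-0.02.$$
Proposition 4.2 now gives $k\leq CN\log(NLk)$, which implies the claim. $\square$

For the main proposition, let $V$ be normal in a group $G$ acting on $X$. Put $Q=G/C_G(V)$, and write its action on $V$ as $\gamma\cdot v$. We assume the following.

- Every element of $Q$ has a representative moving $p$ by at most $1$.
- $V=V_1\oplus\dots\oplus V_s$, where each $V_i$ is $Q$-invariant.
- Subsets $Z_i\subset V_i$ are given, with $0\in Z_i$, and some element of $V_i\setminus Z_i$ moves $p$ by at most $1$.

For a set $I$ of indices, let $Q_I$ be the kernel of the action on $\bigoplus_{j\in I}V_j$. For $i\notin I$, define $w(i\mid I)$ as the largest real number $w$ such that
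$$\Pr\big(\gamma_1\cdot v+\dots+\gamma_{12}\cdot v=z\big)\leq e^{-w}/|Z_i|$$
for all $v\in V_i\setminus Z_i$ and $z\in V_i$. Here the $\gamma_j$ are independent and uniform in $Q_I$.

**Proposition 5.2.** *Given weights $a_1,\dots,a_s\geq0$, there are distinct indices $i_1,\dots,i_k$, carrying at least half of the total weight, such that*
$$\sum_{j=1}^k\Big[w\big(i_j\mid\{i_1,\dots,i_{j-1}\}\big)-0.02\Big]\leq CN\log(Ns).$$

*Proof:* **Step (1). Many automorphisms nearly preserve displacement.** For $x\in\Omega$, let $\mathcal G_x$ be the set of $\gamma\in Q$ such that
$$(CN)^{-1}\delta_v(x)\leq\delta_{\gamma\cdot v}(x)\leq CN\delta_v(x)\qquad\text{for all }v\in V.$$
We claim that
$$|\mathcal G_x|\geq N^{-CN}|Q|.\tag{5.1}$$
Let $S\subset B_2$ be the set in Lemma 2.3(2), and let $\tilde\gamma$ be the given representative of $\gamma$. The sets $\tilde\gamma^{-1}S$ lie in $B_3$. By (1.1), some point $z$ lies in at least $N^{-CN}|Q|$ of them.

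For each such $\gamma$, the number $\delta_{\gamma\cdot v}(x)$ is within a factor $C\sqrt N$ of $\delta_{\gamma\cdot v}(\tilde\gamma z)=\delta_v(z)$. So $\gamma\gamma_0^{-1}\in\mathcal G_x$ for any two such elements $\gamma,\gamma_0$. This proves (5.1).

**Step (2). Choice of the indices.** Apply Lemma 3.1 to each set $V_i\setminus Z_i$, obtaining functions $\lambda_i$ and $r_i$. Call $x$ *typical for $i$* if
$$N^{-C}r_i(x_0)\leq\lambda_i(x)\leq N^Cr_i(x_0).$$
By Markov's inequality, we can fix $x_0$ with two properties. First, $\mu_{x_0}(\Omega)\geq0.9$. Second, the indices whose typical points have $\mu_{x_0}$-measure at least $0.9$ carry at least half of the weight.

Relabel these indices $1,\dots,k$ so that $r_1\leq\dots\leq r_k$. Put
$$W_i=V_1\oplus\dots\oplus V_i,\qquad Q_i=Q_{\{1,\dots,i\}},\qquad w_i=w(i\mid\{1,\dots,i-1\}),$$
with $W_0=0$ and $Q_0=Q$.

For $x\in\Omega$, consider the proportion of the $Q_i$-cosets inside a given $Q_{i-1}$-coset which meet $\mathcal G_x$. Let $e^{-d_i(x)}$ be the largest such proportion. Then $|\mathcal G_x|\leq|Q|\prod_ie^{-d_i(x)}$. By (5.1),
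$$\sum_id_i(x)\leq CN\log N.\tag{5.2}$$

Take a coset realizing $d_i(x)$, and translate it by the inverse of one of its elements in $\mathcal G_x$. This gives a set $\Sigma_i\subset Q_{i-1}$ whose image in $Q_{i-1}/Q_i$ has density $e^{-d_i(x)}$. Its elements increase displacement at $x$ by a factor at most $CN^2$.

**Step (3). Commutators produce entropy.** Let $x\in\Omega$ be typical for $i$, and suppose $w_i>12d_i(x)$. Take any $v\in W_i$ whose $V_i$-component is outside $Z_i$. Consider the elements
$$\sum_{j=1}^{12}(\sigma_j\cdot v-v),\qquad\sigma_j\in\Sigma_i.$$
They lie in $V_i$, because $Q_{i-1}$ acts trivially on $W_{i-1}$. They have displacement at most $CN^2\delta_v(x)$ at $x$. By the definition of $w_i$, they take at least
$$|Z_i|e^{w_i-12d_i(x)}>|Z_i|\tag{5.3}$$
different values.

This has two consequences. First, one of these values is outside $Z_i$, so $\lambda_i(x)\leq CN^2\delta_v(x)$. Thus in $X/W_{i-1}$, every element of $V_i\setminus Z_i$ moves $x$ by at least $cN^{-2}\lambda_i(x)$. Second, choose $v\in V_i$ realizing $\lambda_i(x)$. Then the number of elements of $V_i$ with displacement at most $CN^2\lambda_i(x)$ is at least the left side of (5.3).

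Put $t_i=N^{C_1}r_i^2$ and $K=N^{2C_1}$, where $C_1$ is a large absolute constant independent of $C_0$. We fix $C_0\geq C_1$, so that $t_i\leq1/\kappa$. The two parts of Lemma 4.3 give
$$h_i(x,t_i)-h_i(x,t_i/K)\geq w_i-12d_i(x)-0.02.\tag{5.4}$$
If $w_i\leq12d_i(x)$, then (5.4) holds because $h_i$ is nondecreasing.

**Step (4).** Inequality (5.4) holds on a subset of $\Omega$ of $\mu_{x_0}$-measure at least $0.8$. Its left side is nonnegative everywhere. Hence
$$\int\big[h_i(x,t_i)-h_i(x,t_i/K)\big]\,d\mu_{x_0}\geq0.8(w_i-0.02)-12\int_\Omega d_i\,d\mu_{x_0}.$$
Sum over $i$ and apply (5.2) and Proposition 4.2. $\square$

We apply this proposition to two kinds of action.

**Corollary 5.3.** *Suppose $Q=G/C_G(V)$ is abelian and $V$ is a direct sum of simple $Q$-modules. Suppose $V$ has generators, and all elements of $Q$ have representatives, which move $p$ by at most $\frac14$. Then $\log|Q|\leq CN\log N$.*

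*Proof:* Choose a minimal family of simple summands on which $Q$ acts faithfully, and divide $X$ and $G$ by the other summands. We may then assume that this family is $V_1,\dots,V_s$. Put $Z_i=\{0\}$.

By minimality, for each $i$ some $\gamma\in Q$ acts nontrivially on $V_i$ alone. Its commutator with a suitable generator of $V$ is a nonzero element of $V_i$ moving $p$ by at most $1$. So Proposition 5.2 applies. Use the weights
$$a_i=\log[Q_{\{1,\dots,i-1\}}:Q_{\{1,\dots,i\}}]\geq\log2,$$
whose sum is $\log|Q|$.

Since $Q$ is abelian and $V_i$ is simple, an element fixing a nonzero vector of $V_i$ fixes all of $V_i$. Thus $w(i\mid I)\geq\log[Q_I:Q_{I\cup\{i\}}]$. If $J$ is the selected set of indices, the sum of the corresponding numbers $w$ is at least
$$\log[Q:Q_J]\geq\sum_{i\in J}a_i\geq\tfrac12\log|Q|.$$
The first inequality follows by adding the indices of $J$ in their original order. We obtain
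$$\tfrac12\log|Q|-0.02s\leq CN\log(Ns).$$
Since $s\leq\log_2|Q|$, the claim follows. $\square$

**Corollary 5.4.** *Suppose $V=\bigoplus_{i=1}^sM_{k_i}(\mathbb F_{q_i})$, with all $k_i\geq18$. Suppose $Q$ is the image of $\prod_i\big(SL_{k_i}(q_i)\times SL_{k_i}(q_i)\big)$, acting by left and right multiplication. If every element of $G$ moves $p$ by at most $1$, then*
$$\sum_ik_i^2\log q_i\leq CN\log N.$$

*Proof:* Fix one summand and drop its index. Let $Z$ consist of the matrices of rank at most $k/4$. Factoring such matrices shows that $|Z|\leq q^{k^2/2}$.

Let $v\notin Z$, and first let $A,B$ be independent uniform $k\times k$ matrices. Write the additive characters of $M_k(\mathbb F_q)$ as $u\mapsto\chi(\operatorname{tr}(\zeta u))$, for a fixed nontrivial character $\chi$ of $\mathbb F_q$. Averaging first over $A$ gives
$$\mathbb E\,\chi(\operatorname{tr}(\zeta AvB))=\Pr(vB\zeta=0)=q^{-\operatorname{rk}(v)\operatorname{rk}(\zeta)}.$$
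There are at most $q^{2kj}$ matrices $\zeta$ of rank $j$. By Fourier inversion, a sum of twelve independent copies of $AvB$ takes each value with probability at most
$$q^{-k^2}\sum_{j\geq0}q^{2kj-3kj}\leq2q^{-k^2}.$$

The density of $SL_k(q)$ among all matrices is at least $1/(4q)$. Conditioning all twenty-four matrices to lie in $SL_k(q)$ raises the bound to at most $q^{73-k^2}$. Hence, for every $I$,
$$w(i\mid I)\geq(k_i^2/2-73)\log q_i\geq\tfrac14k_i^2\log q_i.$$
Apply Proposition 5.2 with $a_i=k_i^2\log q_i$, and use $s\leq\sum a_i$. $\square$

## Part III. Fundamental groups

### 6. Finite covering groups

We write $F(G)$ for the Fitting subgroup, the largest normal nilpotent subgroup of $G$, and $\Phi(G)$ for the Frattini subgroup. We use two theorems on a finite solvable group $R$ (see [MW, Theorems 1.12 and 3.5]).

- **Gaschütz.** The group $F(R)/\Phi(R)$ is a faithful, completely reducible $R/F(R)$-module, possibly of mixed characteristic.
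- **Pálfy–Wolf.** If $R$ acts faithfully and completely reducibly on such a finite module $E$, then $|R|\leq|E|^{9/4}$.

Together they give
$$|R|\leq|F(R)|^{13/4}.\tag{6.1}$$

**Lemma 6.1.** *Suppose a finite $\ell$-group $P$, with $\ell$ prime, has a faithful family of irreducible complex representations of degree at most $k$. Then it has an abelian subgroup $A$ with $|P|\leq|A|^{1+\log_2k}$.*

*Proof:* Let $b$ be the largest order of an abelian subgroup of $P$. Take a minimal faithful subfamily, with $z$ members. For each member, the intersection of the kernels of the others is a nontrivial normal subgroup. It therefore contains a central element of order $\ell$. These $z$ elements are independent, so $\ell^z\leq b$.

Every nonlinear irreducible representation of $P$ is induced from a normal subgroup of index $\ell$. Intersect these subgroups over the subfamily. The intersection has index at most $b$, and has a faithful family of irreducible representations of degree at most $\max(1,k/\ell)$. After at most $\log_2k$ repetitions we reach an abelian subgroup. $\square$

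From the classification of finite simple groups and their standard subgroup structure [GLS], we use the following facts. Recall that a section is a quotient of a subgroup. Every nonabelian finite simple group $S$ has a section $E\rtimes A$, where $E$ is elementary abelian and $A\neq1$ is abelian and acts faithfully and coprimely. For example, one can obtain it from a minimal non-nilpotent subgroup. Moreover, one of the following holds.

- **(a)** $S$ is alternating of degree $d$. We can take $|A|=3^{\lfloor d/4\rfloor}$, using a product of copies of $A_4$.
- **(b)** $S$ is sporadic, or of Lie type with rank at most $100$. We can arrange $\log|S|\leq C\log|A|$. For Lie type over $\mathbb F_q$ with $q\geq4$, use the torus of a rank one section acting on a root group, which gives $|A|\geq(q-1)/2$. The other groups in this case have bounded order.
- **(c)** $S$ is classical of rank greater than $100$. A Levi subgroup gives a section $PSL_{2k}(q)$ with $k\geq18$ and $\log|S|\leq Ck^2\log q$. Its block triangular matrices give the action in Corollary 5.4.

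**Theorem 6.2.** *Let $G$ act on $X$, and put $F=F(G)$. Suppose $F$ is generated by elements moving $p$ by at most $\frac14$, and every coset of $F$ contains such an element. Then*
$$\log[G:F]\leq CN\log^2N.$$

*Proof:* Let $R$ be the solvable radical of $G$, so that $F(R)=F$.

**Step (1). The solvable part.** The group $V=F/\Phi(R)$ acts on $X/\Phi(R)$. Apply Proposition 5.1 to the quotient of $V$ onto each Sylow subgroup $V_q$. This gives $\dim V_q\leq CN^3$.

Put $P=F(R/F)$. The module $V$ is faithful and completely reducible for $R/F$. So the Sylow $\ell$-subgroup $P_\ell$ of $P$, which is normal in $R/F$, acts trivially on $V_\ell$. It therefore acts faithfully on $\bigoplus_{q\neq\ell}V_q$.

Representations in coprime characteristic lift to characteristic zero with the same degrees and kernels. Lemma 6.1 thus applies to each $P_\ell$, with $k=CN^3$. The product of the resulting abelian subgroups is an abelian subgroup $A\leq P$ with
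$$\log|P|\leq C\log N\cdot\log|A|.$$

By Maschke's theorem, $V$ is a completely reducible $A$-module. Corollary 5.3, applied to the preimage of $A$ in $R/\Phi(R)$, gives $\log|A|\leq CN\log N$. Now (6.1), applied to $R/F$, gives
$$\log[R:F]\leq CN\log^2N.$$

**Step (2). The remaining part.** The socle of $G/R$ is a product $S_1\times\dots\times S_j$ of nonabelian simple groups, and $G/R$ embeds in its automorphism group. Finite simple groups are $2$-generated, so
$$[G:R]\leq j!\prod_i|S_i|^2.\tag{6.2}$$
Every section of $G/R$ acts freely on a quotient of $X$, and each of its elements moves the base point by at most $\frac14$.

Apply Corollary 5.3 to the product of the sections $E_i\rtimes A_i$. We get
$$\sum_i\log|A_i|\leq CN\log N.$$
In particular, $j\leq CN\log N$. The degrees of the alternating factors also sum to at most $CN\log N$. So $j!$ and the factors of type (a) contribute at most $CN\log^2N$ to the logarithm of (6.2).

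The factors of type (b) contribute at most $CN\log N$. Corollary 5.4, applied to the product of the sections in (c), gives the same bound for the factors of type (c). Together with Step (1), this proves the theorem. $\square$

### 7. Proof of the main theorem

*Proof of Theorem 0.3:* **Step (1). Localization.** We use a time change, as in Han–Sturm [HS]. By Laplacian comparison and Greene–Wu smoothing [GW], there is a smooth function $\phi:M\to[0,1]$ with
$$\phi=1\text{ on }B_{1/4}(p),\qquad\phi=0\text{ outside }B_{3/4}(p),$$
$$|\nabla\phi|\leq C,\qquad\Delta\phi\geq-Cn.$$
Let $\hat M$ be the component of $\{\phi>0\}$ containing $p$. Give it the metric $\hat g=\phi^{-2}g$ and the measure $\phi^{-2}\mathrm{vol}_g$. The metric is complete because $\phi$ is Lipschitz and vanishes on the boundary.

With $\omega=-\log\phi$, the weight relative to $\mathrm{vol}_{\hat g}$ is $\varphi=(n-2)\omega$. The conformal change formulas give
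$$\widehat{Rc}_{2n}=Rc-(\Delta\omega)g-\frac{(n-2)(2n-2)}n\,d\omega\otimes d\omega.$$
Consequently
$$\widehat{Rc}_{2n}\geq\big[-(n-1)\phi^2+\phi\Delta\phi-(2n+1)|\nabla\phi|^2\big]\hat g\geq-Cn\,\hat g.$$
After multiplying distances by a constant depending only on $n$, the covers of $\hat M$ satisfy the assumptions of Section 1.

**Step (2). Short generators.** Let $\Gamma$ be the image of $\pi_1(B_\epsilon(p),p)$ in $\pi_1(\hat M,p)$. Since $\hat M\subset B_1(p)$, it suffices to prove the conclusion for $\Gamma$. This group is generated by finitely many loops of $g$-length at most $3\epsilon$.

Apply Theorem 0.1 to the rescaled ball $B_{1/4}(p)$. For small $\epsilon$, it shows that the Fitting subgroup $F$ of $\Gamma$ has index at most some $w_0(n)$. Each coset of $F$ contains a word of length at most $w_0$ in the generators. Also, $F$ is generated by words of length at most $2w_0+1$. Choose $\epsilon=\epsilon(n)$ so small that these words move the lifted base point by at most $\frac14$ in the rescaled metric.

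**Step (3). A finite quotient.** By Hirsch's theorem [Ro, 5.4.18], a virtually polycyclic group which is not nilpotent has a finite quotient which is not nilpotent. Apply this to each of the finitely many normal subgroups of $\Gamma$ which properly contain $F$. Intersect $F$ with the normal cores of the resulting kernels.

We obtain a normal subgroup $\Gamma_1\leq F$ of finite index in $\Gamma$, such that
$$F(\Gamma/\Gamma_1)=F/\Gamma_1.$$
The finite group $\Gamma/\Gamma_1$ acts freely on the quotient of the universal cover of $\hat M$ by $\Gamma_1$. By Step (2), Theorem 6.2 applies. Hence
$$[\Gamma:F]\leq\exp(Cn\log^2n).\qquad\square$$

*Proof of Corollary 0.4:* Let $\Gamma\leq\pi_1(M,p)$ be finitely generated. Rescale so that a generating set is represented by loops in $B_{\epsilon(n)}(p)$. The conclusion of Theorem 0.3 passes to subgroups and quotients. So $\Gamma$ has a normal nilpotent subgroup $F$ of the stated index.

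The group $F$ is finitely generated. Rescale again so that its generators move the base point by at most $1$. For each prime $q$, Proposition 5.1 bounds the dimension of $F/[F,F]F^q$ by $Cn^2\log^2n$. The maximum of these dimensions is the minimal number of generators of the nilpotent group $F$. At most $\log_2[\Gamma:F]$ further elements are needed to generate $\Gamma$. $\square$
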